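\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\La}{\Lambda}
\newcommand{\vp}{\varphi}
\newcommand{\hG}{\widehat{G}}
\newcommand{\LG}{{}^{L}G}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cW}{\mathscr{W}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\ZZ}{\mathbb{Z}}
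\newcommand{\FS}{\mathrm{FS}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GSp}{GSp}

\title{Local Langlands in families and formal degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a quasi-split connected reductive group over a $p$-adic field, and let $\ell\neq p$ be a prime which exceeds the Coxeter number of $G$ and does not divide the degree of its splitting field. We prove that an invariant function on the moduli space of Langlands parameters of $G$ is $\ell$-integral as soon as it is integral along tori. We then reduce the conjectural local Langlands correspondence in families to statements about complex representations: if the Fargues--Scholze correspondence is bijective on the generic cuspidal representations of the Levi subgroups of $G$, then the conjecture holds at $\ell$ for all these groups if and only if the formal degree conjecture holds for these representations up to $\ell$-adic units. The prime $\ell$ need not be banal. As a consequence we obtain the conjecture, and a parametrization of the generic $\ell$-blocks, for even special orthogonal groups, $\GSp_4$ and $\SL_n$.
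\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The representations of a $p$-adic group over rings in which $p$ is invertible have been approached from two directions. On the side of types, Helm--Kurinczuk--Skodlerack--Stevens have refined the theory of semisimple characters in \cite{HKSS1}, and used it in \cite{HKSS2} to decompose the representations of classical groups into blocks. On the Galois side, moduli spaces of Langlands parameters over such rings were constructed by Dat--Helm--Kurinczuk--Moss \cite{DHKM1}, Zhu \cite{Zhu} and Fargues--Scholze \cite{FS}. The two should be joined by the \emph{local Langlands correspondence in families}, which is one of the motivations given in \cite{HKSS2} for studying blocks. This is the conjecture \cite[Conjecture 1.1]{DHKM2} that the ring of invariant functions on the moduli space is the endomorphism ring of a Gelfand--Graev representation. For $\GL_n$ it goes back to Emerton--Helm \cite{EH} and was proved by Helm \cite{Helm} and Helm--Moss \cite{HM}. For a general group it is deduced in \cite{DHKM2} from expected properties of the complex correspondence, but only after inverting every non-banal prime, and these are the primes at which the interesting congruences occur.

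In this work we treat the non-banal primes for an arbitrary quasi-split group $G$ over a $p$-adic field $F$, apart from a finite set of primes which does not depend on the residue field. We fix a prime $\ell\neq p$ which divides neither the order of the absolute Weyl group of $G$ nor the degree of its splitting field, and we put $\La=\overline{\ZZ}_\ell$ and $K=\overline{\mathbb Q}_\ell\simeq\mathbb C$. We write $\fA_G$ for the ring of invariant functions on the moduli space of parameters over $\La$, and $\fE_G$ for the endomorphism ring of the Gelfand--Graev representation $\ind_U^G\psi$ over $\La$. Fargues and Scholze construct a homomorphism from $\fA_G$ to the integral Bernstein centre, and hence a homomorphism
\[
\FS_G:\fA_G\longrightarrow\fE_G .
\]
The conjecture, at $\ell$ and for their correspondence, says that $\FS_G$ is an isomorphism.

\subsection{Integrality along tori}
The ring $\fA_G$ is far from normal. It records all congruences between parameters, and in general no presentation of it is known. Our first theorem says that these congruences can all be detected inside tori.

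\begin{theorem}[see Theorem~\ref{thmTori}]\label{thmA}
Let $x$ be an invariant regular function on the moduli space of parameters over $K$. Then $x\in\fA_G$ if and only if, for every parameter $\vp$ over $\La$ and every torus $T\subseteq\hG$ normalized by $\vp(W_F)$, the function $\xi\mapsto x(\xi\vp)$ on the scheme of cocycles $Z^1(W_F,T)$ is integral.
\end{theorem}

\subsection{Local Langlands in families}
We use two expected properties of complex representations. The first is the following, where $\vp_\pi$ denotes the Fargues--Scholze parameter of $\pi$.
\begin{enumerate}
\item[(H)] For every Levi subgroup $M$ of $G$, the map $\pi\mapsto\vp_\pi$ is a bijection from the generic irreducible cuspidal $K$-representations of $M$ to the elliptic parameters of $M$.
\end{enumerate}
The second is the conjecture of Hiraga--Ichino--Ikeda \cite{HII}, which predicts that the formal degree $d(\pi)$ of such a representation is a number $\delta(\vp_\pi)$ given by its adjoint $\gamma$-factor, see \S\ref{subsecFormal}. Our main theorem says that nothing more is needed, and that the second property cannot be avoided.

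\begin{theorem}[see Theorem~\ref{thmMain}]\label{thmB}
Suppose that $\ell$ exceeds the Coxeter number of $G$ and that \textup{(H)} holds. Then $d(\pi)/\delta(\vp_\pi)\in\La$ for every generic irreducible cuspidal representation $\pi$ of a Levi subgroup of $G$, and the following are equivalent:
\begin{enumerate}[\upshape(a)]
\item $\FS_M:\fA_M\to\fE_M$ is an isomorphism for every Levi subgroup $M$ of $G$;
\item all the ratios $d(\pi)/\delta(\vp_\pi)$ are $\ell$-adic units.
\end{enumerate}
\end{theorem}

There is no restriction on $p$, on the depth, or on the order of $q$ modulo $\ell$, and neither types nor zeta integrals are used. The theorem resembles the Wiles--Lenstra numerical criterion, with the formal degree in the role of the congruence number.

\subsection{Even orthogonal groups and blocks}
Both properties are known for several groups, and for these we obtain the conjecture itself. Even orthogonal groups were not covered by \cite{DHKM2}, even at banal primes.

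\begin{theorem}[see Theorem~\ref{thmExamples} and Corollary~\ref{corBlocks}]\label{thmC}
Let $G$ be a quasi-split group $\SO_{2n}$ with $n\geqslant2$ and $\ell>2n-2$, or $\GSp_4$ with $\ell>4$, or $\SL_n$ with $\ell>n$. Then $\FS_G$ is an isomorphism. It induces bijections between the generic irreducible $\overline{\mathbb F}_\ell$-representations of $G$ and the semisimple parameters over $\overline{\mathbb F}_\ell$, and between the generic blocks of $\Rep_\La(G)$ and the connected components of the moduli space.
\end{theorem}

For a general group we prove neither (H) nor the formal degree conjecture, so Theorem~\ref{thmB} is then a reduction to characteristic zero. We also say nothing about the excluded small primes.

\subsection{Earlier work}
The proof of Helm and Moss rests on converse theorems for $\gamma$-factors in families. In that direction, Girsch--Kurinczuk \cite{GK} have recently constructed an integral transfer between the rings $\fE_G$ of classical and general linear groups. Over $\mathbb C$, see Helm--Solleveld--Xu \cite{HSX} for a categorical generic correspondence, and Cotner--Feng \cite{CF} for the Fargues--Scholze parameters of tame cuspidal representations.

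Our method is closer to work on finite reductive groups. Theorem~\ref{thmA} is an analogue on the Galois side of the description of Gelfand--Graev endomorphism rings by Curtis homomorphisms, due to Bonnaf\'e--Kessar \cite{BK}, and used for $\GL_n$ in \cite{Helm}. The idea of comparing two orders through a symmetrizing form is taken from Li--Shotton \cite{LiS}. The functions of Appendix~\ref{appLef} generalize Hall--Littlewood polynomials, and their construction as traces is modelled on the coherent Springer theory of \cite{BZCHN,Zhu}.

\subsection{Structure of the paper}
Section~\ref{secPrelim} recalls the two rings and relates formal degrees to a trace on $\fE_G$. In Section~\ref{secComp} we describe a connected component of the moduli space by two generators, and determine a finite local subring $\fB$ of its ring of functions. In Section~\ref{secTori} we filter functions by their growth in the Frobenius element, show that leading terms lift to integral functions, and deduce Theorem~\ref{thmA}. Theorem~\ref{thmB} is proved in Section~\ref{secMain}. The idea is that the leading terms of an element of $\fE_G$ live on proper Levi subgroups, where they are controlled by induction. After removing them we are left with a locally constant function. This lies in $\fB$ provided that the trace is a perfect pairing on $\fB$, which can be tested on a single formal degree. Section~\ref{secExamples} contains the applications, and the appendices contain two technical proofs.

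\section{Preliminaries}\label{secPrelim}

\subsection{Notation}
Let $F$ be a finite extension of $\mathbb Q_p$ with residue cardinality $q$, Weil group $W_F$ and inertia group $I_F$. Let $\La$ and $K$ be as above and let $k$ be the residue field of $\La$. We fix an isomorphism $K\simeq\mathbb C$, and with it $\sqrt q\in\La$. For $a,b\in K^\times$ we write $a\doteq b$ if $a/b\in\La^\times$. If $Y$ is a flat affine $\La$-scheme, an element of $\cO(Y)\otimes K$ is \emph{integral} if it lies in $\cO(Y)$.

We identify $G$ with its group of $F$-points, and fix a Borel pair, with unipotent radical $U$, and a non-degenerate character $\psi:U\to\La^\times$. Levi subgroups of $G$ are standard and include $G$. \emph{Generic} refers to $\psi$, or to $\psi|_{U\cap M}$ for a Levi subgroup $M$. Let $\Omega$ be the absolute Weyl group, let $Q$ be the Galois group of the splitting field, and put $\LG=\hG\rtimes Q$ over $\La$. We assume throughout that
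\[
\ell\nmid p\,|\Omega|\,|Q|.
\]
The Coxeter number $h_G$ is the largest Coxeter number of a simple factor, and is $1$ for a torus. A prime greater than $h_G$ does not divide $|\Omega|$. All our conditions on $\ell$ pass to Levi subgroups.

\subsection{Langlands parameters}\label{subsecPar}
Let $X_G$ be the $\La$-scheme of $\ell$-adically continuous $L$-homomorphisms $W_F\to\LG$. By \cite{DHKM1} (see also \cite[Chapter VIII]{FS}), its connected components $X_c$ are affine, of finite type, flat and reduced. The rings $\fA_c=\cO(X_c)^{\hG}$ are of finite type, and their points over $K$ or $k$ are the conjugacy classes of semisimple parameters in $X_c$. We put $\fA_G=\prod_c\fA_c$, and regard elements of $\fA_c\otimes K$ as functions of semisimple parameters over $K$.

Let $Z_G$ be the identity component of the group of $Q$-fixed points in the centre of $\hG$. It acts on $X_c$ by unramified twisting. A semisimple parameter over $K$ is \emph{elliptic} if the identity component of its centralizer in $\hG$ is $Z_G$. Every semisimple parameter comes from an elliptic parameter $\vp$ of a Levi subgroup $M$, and $(M,\vp)$ is unique up to the relative Weyl group. The twists of $\vp$ by $Z_M$ make up a connected component of some $\Spec(\fA_c\otimes K)$, and this component is normal \cite[\S6.3]{DHKM1}.

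\subsection{Gelfand--Graev representations}
Let $\cW_G=\ind_U^G\psi$ be the compactly induced representation over $\La$, and $\fE_G=\End_G(\cW_G)$. We use the following facts.
\begin{enumerate}[(W1)]
\item The summand of $\cW_G$ of depth at most $r$ is finitely generated and projective. On representations of depth at most $r$ it represents the functor of $(U,\psi)$-coinvariants (\cite[Appendix A]{Han}, \cite[\S5]{DHKM2}).
\item The component of $\cW_G\otimes K$ in a Bernstein block is non-zero if and only if the cuspidal support of the block is generic, and its endomorphism ring is then the centre of the block \cite{BH}.
\item The Jacquet module of $\cW_G$ for the parabolic subgroup opposite to a standard one, with Levi factor $M$, is isomorphic to $\cW_M$ (\cite[Theorem 2.2]{BH}; the proof is valid over $\La$).
\end{enumerate}

As $\ell\nmid|\Omega|$, Fargues and Scholze \cite[Chapters VIII, IX]{FS} construct a homomorphism from $\fA_G$ to the centre of the category $\Rep_\La(G)$ of smooth representations. It induces $\FS_G$ and decompositions $\cW_G=\bigoplus_c\cW_c$ and $\fE_G=\prod_c\fE_c$. The resulting map $\pi\mapsto\vp_\pi$ is the usual one for tori and general linear groups. It is compatible with products, twisting, normalized parabolic induction, and homomorphisms which induce an isomorphism of adjoint groups \cite[Theorem I.9.6]{FS}.

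\begin{lemma}\label{lemGeneric}
Suppose that \textup{(H)} holds. Then $\cW_c$ is finitely generated and projective, and $\FS_G$ gives inclusions $\fA_c\subseteq\fE_c\subseteq\fA_c\otimes K$. Further:
\begin{enumerate}[\upshape(i)]
\item $\fE_c$ is stable under twisting by $Z_G(\La)$;
\item for a Levi subgroup $M$, restriction of functions to $X_M$ maps $\fE_G$ into $\fE_M$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (H), every semisimple parameter comes from a generic cuspidal pair $(M,\pi)$. Suppose that two such pairs give the same parameter. Then some $n\in G$ carries $(M,\vp_\pi)$ to $(M',\vp_{\pi'})$. The representation ${}^n\pi$ is generic by Rodier's heredity, since it induces to a representation with the same constituents as $\pi$ does. It has the same parameter as $\pi'$, so ${}^n\pi\simeq\pi'$. Thus generic cuspidal supports are in bijection with semisimple parameters.

By compatibility with twisting, each generic component of the Bernstein variety is mapped bijectively onto a connected component of some $\Spec(\fA_c\otimes K)$. The target is normal, so this map is an isomorphism. Finitely many Bernstein components lie over $c$, so the torsion-free module $\cW_c$ has bounded depth. Now (W1) and (W2) give the first assertions. Assertion (i) holds because $\cW_G$ is isomorphic to its twists by $\La$-valued unramified characters. For (ii), an element of the Bernstein centre acts on a normalized Jacquet module by its restriction to $M$, and we apply (W3).
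\end{proof}

\subsection{Formal degrees}\label{subsecFormal}
We normalize all Haar measures so that open pro-$p$ subgroups have volume in $p^{\ZZ}$. Let $A$ be the maximal split central torus of $G$, so that $\dim A=\dim Z_G$. For an irreducible cuspidal representation $\pi$, let $d(\pi)$ be the formal degree on $G/A$ of a unitary twist of $\pi$. Let $\hG^\natural\subseteq\hG$ be the dual group of $G/A$. For an elliptic parameter $\vp$ we put
\[
\delta(\vp)=\frac{|\gamma(0,\Ad\circ\vp)|}{|Z_{\hG^\natural}(\vp)|},
\]
where $\Ad$ is the representation on $\Lie\hG/\Lie Z_G$. For generic $\pi$ the conjecture of \cite{HII} says that $d(\pi)=\delta(\vp_\pi)$, for a measure which differs from ours by a power of $\sqrt p$. In particular it implies $d(\pi)\doteq\delta(\vp_\pi)$.

Let $G^1$ be the subgroup generated by the compact subgroups of $G$. We will use that
\begin{equation}\label{eqIndex}
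[G:AG^1]\ \text{ and }\ |Z_G\cap\hG^\natural|\ \text{ are prime to }\ell .
\end{equation}
Indeed, let $\Omega\rtimes Q$ act on the cocharacters of a maximal torus of $G$. Both numbers divide the index of the invariants in the torsion-free coinvariants, which divides a power of $|\Omega||Q|$.

Assume (H). Then $\cW_c$ is the image of an idempotent matrix over the Hecke algebra of $G$, and its endomorphisms are given by matrices $(y_{ij})$ over this algebra. We define a $\La$-linear map
\[
\tau:\fE_c\longrightarrow\La,\qquad \tau(y)=\sum_iy_{ii}(1).
\]
As evaluation at $1$ is a trace on the Hecke algebra, $\tau$ does not depend on the presentation. The same formula defines its $K$-linear extension.

\begin{lemma}\label{lemTrace}
Let $\pi$ be a generic irreducible cuspidal $K$-representation with $\vp_\pi\in X_c$, and let $e_\pi\in\fE_c\otimes K$ be the idempotent of its Bernstein block. Then
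\[
\tau(e_\pi)\doteq(q-1)^{-\dim Z_G}\,d(\pi)\qquad\text{and}\qquad\tau(e_\pi)^{-1}e_\pi\in\fE_c .
\]
\end{lemma}

\begin{proof}
The space $\Hom_G(\cW_G,\pi)=\Hom_{G^1}(\ind_U^{G^1}\psi,\pi)$ is a line. So exactly one irreducible summand $\pi_0$ of $\pi|_{G^1}$ occurs in $\ind_U^{G^1}\psi\otimes K$, and it has multiplicity one in both. Hence $\pi|_{G^1}$ is a sum of inequivalent conjugates of $\pi_0$, and $e_\pi(\cW_G\otimes K)=\ind_{G^1}^G\pi_0$. This is cut out by an idempotent of the Hecke algebra which is $d(\pi_0)$ times a matrix coefficient with value $1$ at $1$, where $d(\pi_0)$ is the formal degree on $G^1$. Thus $\tau(e_\pi)=d(\pi_0)$.

Let $G_0\supseteq AG^1$ be the stabilizer of $\pi_0$. For $\pi$ unitary, a diagonal matrix coefficient of a vector in $\pi_0$ is supported on $G_0$, and Schur orthogonality on each coset of $AG^1$ gives
\[
d(\pi_0)=[G_0:AG^1]\operatorname{vol}(A\cap G^1)^{-1}d(\pi).
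\]
With \eqref{eqIndex} this proves the first assertion.

On the vectors fixed by an open pro-$p$ subgroup $J$, with idempotent $e_J$, the projector onto the block of $\pi$ acts by the compactly supported function $g\mapsto d(\pi_0)\operatorname{tr}\pi(e_Jg^{-1})$ on $G^1$. These traces lie in $\La$, because $\pi|_{G^1}$ has compactly supported coefficients and so contains a stable lattice. Hence $d(\pi_0)^{-1}e_\pi$ preserves $\cW_G$.
\end{proof}

\section{Components of the moduli space}\label{secComp}

\subsection{Reduction to two generators}
We begin with some consequences of our assumption on $\ell$.

\begin{lemma}\label{lemPrimeToL}
\begin{enumerate}[\upshape(i)]
\item The normalizer in $\LG(K)$ of a torus of $\hG$ acts on it through a finite group of order prime to $\ell$.
\item An element $g\in\hG(K)$ of $\ell$-power order lies in a torus which has the same centralizer in $\LG$ as $g$.
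\item The centralizer in $\hG$ of any subset of $\LG(K)$ has component group of order prime to $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) the normalizer acts through a subquotient of $\Omega\rtimes Q$. For (ii), let $\widehat T$ be a maximal torus containing $g$, and let $\Omega_g$ be the stabilizer of $g$ in $\Omega\rtimes Q$. The component group of $\widehat T^{\Omega_g}$ is killed by $|\Omega_g|$, so $g$ lies in the identity component $T'$. The centralizer of $g$ is generated by elements of the normalizer of $\widehat T$ which act through $\Omega_g$, and by the root groups with $\alpha(g)=1$. The reflection in such a root lies in $\Omega_g$, so the root is trivial on $T'$. This proves (ii). Finally, a component of $\ell$-power order contains an element of $\ell$-power order, and by (ii) such an element lies in the identity component.
\end{proof}

Let $I'$ be the kernel of a surjection $t_\ell:I_F\to\ZZ_\ell$. Choose $i_0\in I_F$ with $t_\ell(i_0)=1$ generating a pro-$\ell$ subgroup, and a Frobenius element with $\Fr\,i_0\,\Fr^{-1}=i_0^q$.

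\begin{proposition}\label{propModel}
Let $X_c$ be a connected component of $X_G$. There are a split reductive subgroup $H$ of $\hG$, with a Borel pair $(B,T)$, and a parameter $\vp_0\in X_c(\La)$ with finite image, such that $\vp_0(I_F)$ centralizes $H$, the element $\theta=\vp_0(\Fr)$ normalizes $H$, $B$ and $T$, and the following hold. In the scheme
\[
\{(\Phi,\sigma)\in H\theta\times H:\ \Phi\sigma\Phi^{-1}=\sigma^q\},
\]
let $X_H$ be the open and closed subscheme on whose special fibre $\sigma$ is unipotent, and put $\fA_H=\cO(X_H)^H$.
\begin{enumerate}[\upshape(i)]
\item The formulas $\vp(\Fr)=\Phi$ and $\vp(i)=\sigma^{t_\ell(i)}\vp_0(i)$, for $i\in I_F$, embed $X_H$ in $X_c$. The scheme $X_H$ is flat and reduced, and every $K$-point of $X_c$ is conjugate into it.
\item $H$ is the identity component of the centralizer of $\vp_0(I')$ in $\hG$.
\item Restriction identifies $\fA_c$ with $\fA_H^\Gamma$, for a finite group $\Gamma$ of order prime to $\ell$ acting on $\fA_H$.
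\end{enumerate}
\end{proposition}

\begin{proof}
By \cite[\S\S3--4]{DHKM1}, there is $\vp_1\in X_c(\La)$ with finite image which normalizes a Borel pair $(B,T)$ of the split reductive group $H=Z_{\hG}(\vp_1(I'))^\circ$, and such that
\[
X_c=\hG\times^{C}Z^1(W_F/I',H).
\]
Here $W_F/I'$ acts on $H$ through $\vp_1$, and $C$ is an open and closed subgroup of $Z_{\hG}(\vp_1(I'))$. The group $\Gamma=C/H$ has order prime to $\ell$ by Lemma~\ref{lemPrimeToL}(iii). By Lemma~\ref{lemPrimeToL}(i), the Weyl group of $H$ has order prime to $\ell$, and hence so has the centre of $H_{\mathrm{der}}$. For the same reason $\vp_1(i_0)$ centralizes $T$. It therefore acts on $H$ as conjugation by a unique element $t\in T\cap H_{\mathrm{der}}$ of $\ell$-power order. By uniqueness $\theta t\theta^{-1}=t^q$, where $\theta=\vp_1(\Fr)$. Thus $i_0\mapsto t^{-1}$, $\Fr\mapsto1$ is a cocycle, and we let $\vp_0$ be the twist of $\vp_1$ by it. For the action through $\vp_0$, the scheme of cocycles is $X_H$.
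\end{proof}

We keep this notation for a fixed $c$. Let $\Omega_H$ be the Weyl group of $H$. Together with $\theta$ it generates a group of automorphisms of $T$ of order prime to $\ell$. We have $Z_G\subseteq T$. The Coxeter number of $H$ is at most $h_G$, because the weights of any $\mathfrak{sl}_2$ in $\Lie\hG$ are at most $2h_G-2$.

A $K$-point $(\Phi,\sigma)$ of $X_H$ is semisimple when $\Phi$ and $\sigma$ are. Then $\sigma$ has $\ell$-power order, and its centralizer $H_\sigma$ is connected, by the proof of Lemma~\ref{lemPrimeToL}(ii) applied to $H$.

\begin{definition}
A point $(\Phi,\sigma)\in X_H(K)$ is \emph{standard} if $\sigma\in T$, and $\Phi$ normalizes $T$ and a Borel subgroup of $H_\sigma$ containing $T$.
\end{definition}

If $(\Phi,\sigma)$ is standard then so is $(t\Phi,\sigma)$ for all $t\in T$. Any point $(\Phi',\sigma)$ has $\Phi'\in H_\sigma\Phi$. By \cite[Theorem 7.5]{St} it is conjugate to some $(t\Phi,\sigma)$ if it is semisimple, and every semisimple point is conjugate to a standard one. So the connected components of $\Spec(\fA_H\otimes K)$ correspond to the conjugacy classes of the elements $\sigma$ which occur.

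\subsection{Toral families}
Write $q=\zeta q_1$ with $\zeta\in\mu_{\ell-1}(\ZZ_\ell)$ and $q_1\in1+\ell\ZZ_\ell$, and let $m$ be the largest power of $\ell$ dividing $q_1-1$. Put $Y=X_*(T)\otimes\ZZ_\ell$. For $w\in\Omega_H$, let $Y_w$ be the $\zeta$-eigenspace of $w\theta$ on $Y$, and put
\[
S_w=Y_w\otimes\mu_m\subseteq T .
\]
Since $w\theta$ has order prime to $\ell$, the module $Y_w$ has a stable complement on which $w\theta-q$ is invertible. Hence $S_w(K)$ is the group of all $\sigma\in T(K)$ of $\ell$-power order with $w\theta(\sigma)=\sigma^q$, and
\begin{equation}\label{eqOrder}
|S_w|\doteq\det(q-w\theta\mid Y).
\end{equation}
Choose a lift $\Phi_w\in N_H(T)(\La)\theta$ of $w\theta$.

\begin{definition}
The \emph{toral family} of $w$ is the morphism $T\times S_w\to X_H$ given by $(t,\sigma)\mapsto(t\Phi_w,\sigma)$. We say that $w$ is \emph{elliptic} if $(T^{w\theta})^\circ=Z_G$, and \emph{maximal} if $Y_w$ has the largest possible rank.
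\end{definition}

\begin{remark}\label{remLevi}
If $w$ is not elliptic, its toral family commutes with a cocharacter $\nu$ of $(T^{w\theta})^\circ$ which is not central in $\hG$. After conjugating by $\hG(\La)$ we may take $\nu$ dominant, and then it is fixed by $Q$. So the family is conjugate to one which factors through $X_M$, for a proper Levi subgroup $M$ of $G$.
\end{remark}

\begin{proposition}\label{propSylow}
Let $w$ be maximal, and let $N$ be the stabilizer of $Y_w$ in $\Omega_H$.
\begin{enumerate}[\upshape(i)]
\item Every $S_{w'}$ is conjugate under $\Omega_H$ to a subgroup of $S_w$.
\item Restriction $\cO(H)^H\to\cO(S_w)^N$ is surjective.
\item If $\ell>h_G$, we can choose the maximal element $w$ so that either $w$ is not elliptic, or there is $s\in S_w(K)$ with $H_s=T$.
\end{enumerate}
\end{proposition}

We prove this in Appendix~\ref{appWeyl}. Let $\fB\subseteq\fA_H$ be the ring of functions $(\Phi,\sigma)\mapsto f(\sigma)$ with $f\in\cO(H)^H$. Then $\fB\otimes K$ is the ring of locally constant functions in $\fA_H\otimes K$. By (i) and (ii), for $w$ maximal,
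\begin{equation}\label{eqB}
\fB\xrightarrow{\ \sim\ }\cO(S_w)^N .
\end{equation}
Now $\cO(S_w)$ is the group algebra of a finite abelian $\ell$-group. So it is local, and the linear form
\[
v(f)=\frac1{|S_w|}\sum_{s\in S_w(K)}f(s)
\]
defines a perfect pairing $(f,g)\mapsto v(fg)$ on it. As $|N|$ is prime to $\ell$, both properties pass to $\fB$.

Parts (i) and (ii) also apply to a $\theta$-stable standard Levi subgroup $L$ of $H$. We write $\Omega_L$ for its Weyl group, and $X_L\subseteq X_H$ for the subscheme where $\Phi\in L\theta$ and $\sigma\in L$. A point of $X_L$ with $\sigma\in T$ is standard for $L$ if and only if it is standard for $H$: in one direction we intersect a Borel subgroup of $H_\sigma$ with $L$, and in the other we adjoin to a Borel subgroup of $L_\sigma$ the roots of $H_\sigma$ in $B$ outside $L$.

\section{Integrality along tori}\label{secTori}

\subsection{Exponents}
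Fix a rational inner product on $X^*(T)\otimes\mathbb R$ invariant under $\Omega_H$ and $\theta$.

\begin{definition}
Let $x\in\fA_H\otimes K$. The \emph{exponents} of $x$ at a standard point $(\Phi,\sigma)$ are the characters which occur in the function $t\mapsto x(t\Phi,\sigma)$ on $T$. We write $\Exp(x)$ for the set of exponents at all standard points.
\end{definition}

The set $\Exp(x)$ is finite and $\Omega_H$-stable. Conjugating by $T$, we see that the exponents at $(\Phi,\sigma)$ are fixed by $\Phi$. For a dominant $\lambda\in X^*(T)$, let $L_\lambda$ be the Levi subgroup whose roots are orthogonal to $\lambda$, so that $\lambda$ is a character of $L_\lambda$. If $\lambda$ is fixed by $\Phi\in N_H(T)\theta$, then $\theta\lambda$ is dominant and conjugate to $\lambda$. Hence $\theta\lambda=\lambda$ and $\Phi\in L_\lambda\theta$. For $\Phi\in L_\lambda\theta$ we write $\lambda(\Phi)=\lambda(\Phi\theta^{-1})$. This is an invariant unit on $X_{L_\lambda}$.

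\begin{lemma}\label{lemPure}
Let $L$ be a $\theta$-stable standard Levi subgroup of $H$ and $\lambda$ a $\theta$-fixed character of $L$. Let $x\in\cO(X_L)^L\otimes K$ have no exponent other than $\lambda$. Then at semisimple points $x(\Phi,\sigma)=\lambda(\Phi)f(\sigma)$, for a function $f$ of the $L$-conjugacy class of $\sigma$. If $x$ is integral on the toral family of a maximal element of $\Omega_L$, we can take $f\in\cO(L)^L$.
\end{lemma}

\begin{proof}
The function $\lambda(\Phi)^{-1}x$ is constant on each family $(T\Phi,\sigma)$ of standard points. This gives the first assertion, and the second is \eqref{eqB} for $L$.
\end{proof}

The next proposition shows that every such function is the leading term of an integral function on $X_H$.

\begin{proposition}\label{propLift}
Let $\lambda$ be dominant and $\theta$-fixed, $L=L_\lambda$, and $f\in\cO(L)^L$. There is $a\in\fA_H$ whose exponents lie in the convex hull of $\Omega_H\lambda$, and such that the coefficient of $\lambda(t)$ in $a(t\Phi,\sigma)$ is $\lambda(\Phi)f(\sigma)$ at every standard point of $X_L$.
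\end{proposition}

\begin{proof}
For $\mu\in\Omega_H\lambda$ and $\sigma\in T$, let $\fn_\mu^\sigma$ be the sum of the root spaces of $H$ with $\alpha(\sigma)=1$ and $(\alpha,\mu)<0$. In Appendix~\ref{appLef} we construct $a\in\fA_H$ such that, at each standard point,
\begin{equation}\label{eqHL}
a(t\Phi,\sigma)=\sum_{\substack{\mu\in\Omega_H\lambda\\ \Phi\mu=\mu}}b_\mu\,\mu(t)\,
\frac{\det(1-q\,t\Phi\mid\fn_\mu^\sigma)}{\det(1-t\Phi\mid\fn_\mu^\sigma)}
\end{equation}
for constants $b_\mu\in K$, with $b_\lambda=\lambda(\Phi)f(\sigma)$ if $\Phi\lambda=\lambda$.

The ratio of determinants is a product of factors $(1-q^jb\beta(t))/(1-b\beta(t))$. Here $b\in K^\times$, and $\beta$ is the sum of a $\Phi$-orbit of $j$ roots, so that $(\beta,\mu)<0$. Take $\eta\in X^*(T)\otimes\mathbb R$ orthogonal to no $\beta$. Expand each factor as a power series in whichever of $\beta(t)^{\pm1}$ pairs negatively with $\eta$. This shows that every exponent $\mu'$ satisfies $(\mu',\eta)\leqslant\max_\mu(\mu,\eta)$. Such $\eta$ are dense, so $\mu'$ lies in the convex hull of the $\mu$.

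Now suppose $\Phi\lambda=\lambda$ and take $\eta$ close to $\lambda$. Then $(\mu,\eta)<(\lambda,\eta)$ for $\mu\neq\lambda$, and all the factors in the term of $\lambda$ have constant term $1$. So the coefficient of $\lambda(t)$ is $b_\lambda$.
\end{proof}

\subsection{Removing leading terms}
The torus $Z_G$ acts on $X_H$ by multiplication on $\Phi$. We call a function \emph{homogeneous} if it is an eigenvector for this action.

\begin{proposition}\label{propDescent}
Let $x\in\fA_H\otimes K$ be homogeneous, and integral on the toral families of all non-elliptic $w$. Then
\[
x=a+\lambda(\Phi)f(\sigma),
\]
where $a\in\fA_H$, $f\in\fB\otimes K$, and $\lambda$ is a $\theta$-fixed character of $H$.
\end{proposition}

\begin{proof}
Let $\mathfrak z\subseteq X^*(T)\otimes\mathbb R$ correspond to $X_*(Z_G)\otimes\mathbb R$ under the inner product. It is fixed pointwise by $\Omega_H$ and $\theta$. As $x$ is homogeneous, all its exponents have the same orthogonal projection $\lambda_0$ on $\mathfrak z$. If $\Exp(x)\subseteq\{\lambda_0\}$, we are done by Lemma~\ref{lemPure} for $L=H$.

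Otherwise let $\lambda$ be a dominant exponent of maximal norm. Then $\lambda\notin\mathfrak z$ and $\theta\lambda=\lambda$. Put $L=L_\lambda$, and let $\nu\in X_*(T)$ correspond to a positive multiple of $\lambda$. It is central in $L$, fixed by $\theta$, and not a cocharacter of $Z_G$. So no element of $\Omega_L$ is elliptic.

Let $\mathbb G_m$ act on $X_L$ by multiplying $\Phi$ by $\nu$, and let $x_\lambda$ be the component of $x|_{X_L}$ of weight $\langle\lambda,\nu\rangle$. Its exponents are those exponents $\mu$ of $x|_{X_L}$ with $(\mu,\lambda)=(\lambda,\lambda)$. Since $|\mu|\leqslant|\lambda|$, this forces $\mu=\lambda$. The toral families of $L$ are equivariant for $\mathbb G_m$, so $x_\lambda$ is integral on them. By Lemma~\ref{lemPure}, $x_\lambda=\lambda(\Phi)f(\sigma)$ at semisimple points, with $f\in\cO(L)^L$.

Let $a$ be attached to $\lambda$ and $f$ by Proposition~\ref{propLift}. Its exponents project to $\lambda_0$, and those outside $\Omega_H\lambda$ have norm less than $|\lambda|$. The character $\lambda$ can be an exponent only at standard points of $X_L$, and there its coefficients in $x$ and $a$ agree. So $x-a$ satisfies the same hypotheses as $x$, has no exponent in $\Omega_H\lambda$, and has no new exponent of norm at least $|\lambda|$. There are finitely many characters of bounded norm, so repeating this step brings us to the first case.
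\end{proof}

\begin{theorem}\label{thmTori}
An element of $\fA_H\otimes K$ lies in $\fA_H$ if and only if it is integral on all toral families. In particular, Theorem~\ref{thmA} holds.
\end{theorem}

\begin{proof}
Let $x$ be integral on all toral families. Since $Z_G\subseteq T$ acts on these families, the same holds for the homogeneous components of $x$, so we may suppose $x$ homogeneous. In Proposition~\ref{propDescent} the function $f$ is then integral on every $S_w$. Thus $f\in\fB$ by \eqref{eqB}, and $x\in\fA_H$. The converse is clear.

For Theorem~\ref{thmA}, note that the toral family of $w$ consists of twists of the parameter $(\Phi_w,1)$ by cocycles with values in $T$, and that $\fA_c=\fA_H\cap(\fA_c\otimes K)$ by Proposition~\ref{propModel}(iii).
\end{proof}

\section{Local Langlands in families}\label{secMain}

We assume (H) in this section, and regard $\fE_c$ as a subring of $\fA_c\otimes K\subseteq\fA_H\otimes K$ by Lemma~\ref{lemGeneric}.

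\subsection{The trace on $\fB$}
Let $R=\fE_c\cdot\fA_H$ be the subring of $\fA_H\otimes K$ generated by $\fE_c$ and $\fA_H$. Let $\av:\fA_H\otimes K\to\fA_c\otimes K$ be the average over $\Gamma$. It is $\fE_c$-linear and sends $\fA_H$ to $\fA_c$, so it sends $R$ to $\fE_c$. Hence the linear form $u=\tau\circ\av$ satisfies
\begin{equation}\label{equ}
u(R)\subseteq\La .
\end{equation}
Fix a maximal $w$. As $v$ gives a perfect pairing on $\fB\subseteq R$, there is a unique $\rho_c\in\fB$ with
\[
u(f)=v(\rho_cf)\qquad\text{for all }f\in\fB\otimes K .
\]

\begin{proposition}\label{propRatio}
Let $\pi$ be a generic irreducible cuspidal $K$-representation of $G$ with $\vp_\pi\in X_c$. Then $w$ is elliptic, $\vp_\pi$ is conjugate to a point $(t\Phi_w,s)$ with $s\in S_w(K)$ and $H_s=T$, and
\[
d(\pi)/\delta(\vp_\pi)\ \doteq\ |S_w|\,\tau(e_\pi)\ \doteq\ \rho_c(s).
\]
\end{proposition}

\begin{proof}
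By (H) the parameter $\vp=\vp_\pi$ is elliptic, and we may take it to be a standard point $(\Phi,s)$. By Proposition~\ref{propModel}(ii), the identity component of its centralizer is $(H_s^\Phi)^\circ$, which must be $Z_G$. The sum of the positive coroots of $H_s$, for a $\Phi$-stable Borel subgroup, is fixed by $\Phi$. Hence $H_s=T$. By Proposition~\ref{propSylow}(i) we may assume $s\in S_w(K)$. Then $\Phi\in T\Phi_w$, and $w$ is elliptic.

We compute $\delta(\vp)$. By Lemma~\ref{lemPrimeToL}(ii), an element of $Z_{\hG^\natural}(\vp)$ of $\ell$-power order lies in $Z_G$, so is trivial by \eqref{eqIndex}. The representation $\Ad\circ\vp$ is self-dual with finite image, so $|\varepsilon(0,\Ad\circ\vp)|$ is a power of $\sqrt q$. Its inertia invariants are $\overline Y\otimes K$, where $\overline Y=Y/Y^{w\theta}$, and Frobenius acts there by $w\theta$. Since $w\theta$ has order prime to $\ell$, the number $\det(1-w\theta\mid\overline Y)$ is an $\ell$-adic unit. Therefore
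\[
\delta(\vp)\doteq\frac{\det(1-w\theta\mid\overline Y)}{\det(1-q^{-1}w\theta\mid\overline Y)}
\doteq\frac1{\det(q-w\theta\mid\overline Y)}\doteq\frac{(q-1)^{\dim Z_G}}{|S_w|},
\]
by \eqref{eqOrder}. With Lemma~\ref{lemTrace} this gives the first relation.

Let $e_s\in\fB\otimes K$ be the characteristic function of the class of $s$. Then $e_\pi$ is the sum of the distinct $\Gamma$-translates of $e_s$, and their number is prime to $\ell$. So $u(e_s)\doteq\tau(e_\pi)$. On the other hand $e_s$ is supported in $S_w$ on one $N$-orbit, so $v(\rho_ce_s)\doteq\rho_c(s)/|S_w|$. This gives the second relation.
\end{proof}

Since $\fB$ is local, $\rho_c$ is a unit as soon as one of its values is a unit. So the relation $d(\pi)\doteq\delta(\vp_\pi)$ holds for all the $\pi$ with $\vp_\pi\in X_c$, or for none.

\subsection{The main theorem}

\begin{theorem}\label{thmMain}
Suppose that $\ell>h_G$ and that \textup{(H)} holds. Let $\pi$ run over the generic irreducible cuspidal $K$-representations of $G$.
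\begin{enumerate}[\upshape(i)]
\item We have $d(\pi)/\delta(\vp_\pi)\in\La$.
\item If $\FS_G$ is an isomorphism, then $d(\pi)\doteq\delta(\vp_\pi)$ for all $\pi$.
\item If $\FS_M$ is an isomorphism for all proper Levi subgroups $M$, and $d(\pi)\doteq\delta(\vp_\pi)$ for all $\pi$, then $\FS_G$ is an isomorphism.
\end{enumerate}
\end{theorem}

The hypotheses pass to Levi subgroups, so Theorem~\ref{thmB} follows by induction on the semisimple rank.

\begin{proof}
Assertion (i) follows from Proposition~\ref{propRatio}, as $\rho_c\in\fB$.

For (ii), Lemma~\ref{lemTrace} shows that $\tau(e_\pi)^{-1}e_\pi$ lies in $\fE_c=\fA_c$. It is locally constant and integral on $S_w$, so it lies in $\fB$, and $v$ takes an integral value on it. Each $\Gamma$-translate of $e_s$ is the characteristic function of a class $s'$ which again gives an elliptic parameter. So $H_{s'}=T$, and this class meets $S_w$ in a free $N$-orbit. Hence $v(e_\pi)\doteq|S_w|^{-1}$, and $(|S_w|\tau(e_\pi))^{-1}\in\La$. Together with (i) and Proposition~\ref{propRatio}, this proves (ii).

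For (iii) we fix $c$ and prove that $R=\fA_H$. This is enough, as then $\fE_c\subseteq\fA_H^\Gamma=\fA_c$.

\emph{Step 1: reduction to locally constant functions.} By Lemma~\ref{lemGeneric}(ii) and our assumption, an element of $\fE_c$ is integral on $X_M$ for every proper Levi subgroup $M$. By Remark~\ref{remLevi} it is integral on the toral families of all non-elliptic elements, and the same then holds for every element of $R$.

By Lemma~\ref{lemGeneric}(i), $R$ is stable under $Z_G(\La)$. Distinct characters of $Z_G$ are linearly independent on $Z_G(k)$, so $R$ is spanned by homogeneous elements. Let $x\in R$ be homogeneous, and write $x=a+\lambda(\Phi)f(\sigma)$ as in Proposition~\ref{propDescent}. Since $\lambda(\Phi)$ is a unit of $\fA_H$, we have $f\in R$. It remains to show that every $f\in R\cap(\fB\otimes K)$ lies in $\fB$.

\emph{Step 2: locally constant functions.} Choose the maximal element $w$ as in Proposition~\ref{propSylow}(iii). If $w$ is not elliptic, then $f$ is integral on $S_w$ by Step 1, and $f\in\fB$ by \eqref{eqB}.

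If $w$ is elliptic, there is $s\in S_w(K)$ with $H_s=T$. The centralizer of the parameter $(\Phi_w,s)$ has identity component $(T^{w\theta})^\circ=Z_G$. So this parameter is elliptic, and by (H) it is $\vp_\pi$ for some $\pi$. By our assumption and Proposition~\ref{propRatio}, $\rho_c$ is a unit of $\fB$. For all $g\in\fB$ we have
\[
v(\rho_cfg)=u(fg)\in\La
\]
by \eqref{equ}. As the pairing on $\fB$ is perfect, $\rho_cf\in\fB$, and hence $f\in\fB$.
\end{proof}

\section{Examples and blocks}\label{secExamples}

\begin{theorem}\label{thmExamples}
Let $G$ be a quasi-split group $\SO_{2n}$ with $n\geqslant 2$, or $\GSp_4$, or $\SL_n$, and suppose $\ell>h_G$. Then $\FS_G$ is an isomorphism.
\end{theorem}

\begin{proof}
The Coxeter numbers are $2n-2$, $4$ and $n$, and $\ell\nmid|Q|$ in each case. By Theorem~\ref{thmB} it is enough to verify, for each Levi subgroup, the bijection in (H) and the relation $d(\pi)\doteq\delta(\vp_\pi)$. Both are compatible with products. For tori and general linear groups the first is the usual local Langlands correspondence, and the second is in \cite[\S3]{HII}. For the first two families it remains to treat $\SO_{2r}$, with $r\geqslant2$, and $\GSp_4$.

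Let $\epsilon$ be the outer automorphism of $\SO_{2r}$ which fixes the Whittaker datum and comes from $\mathrm O_{2r}$. We use Arthur's classification \cite{Art}, M{\oe}glin's description of the cuspidal members of a packet \cite{Moe}, and the fact that a tempered packet has exactly one generic member \cite{Ato}. They give a bijection from the $\epsilon$-orbits of generic irreducible cuspidal representations to the $\mathrm O_{2r}$-conjugacy classes of elliptic parameters. Moreover, $\pi$ is fixed by $\epsilon$ if and only if its class is a single $\SO_{2r}$-conjugacy class, see \cite[\S3]{AG}. By \cite[Theorem II]{DvHKZ}, $\vp_\pi$ belongs to this class. As $\vp_{\epsilon\pi}=\epsilon(\vp_\pi)$, the bijection in (H) follows. The formal degree conjecture for $\SO_{2r}$ is proved in \cite{BP}.

For $\GSp_4$, the correspondence of Gan--Takeda \cite{GT} matches the generic cuspidal representations with the elliptic parameters. It agrees with that of Fargues--Scholze by \cite[Theorem II]{DvHKZ}, and the formal degree conjecture is proved in \cite{GI}.

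A Levi subgroup of $\SL_n$ is $M=\widetilde M\cap\SL_n$, with $\widetilde M$ a product of general linear groups. An irreducible cuspidal representation $\widetilde\pi$ of $\widetilde M$ restricts to $M$ without multiplicity, and has exactly one generic constituent $\pi$. This identifies the generic irreducible cuspidal representations of $M$ with the classes of the $\widetilde\pi$ under twisting by characters of $\widetilde M/M$ \cite{Tad}. Similarly, the elliptic parameters of $M$ are the twist classes of those of $\widetilde M$, by Tate's lifting theorem. Compatibility with the inclusion $M\subseteq\widetilde M$ gives the bijection. Modulo split centres, this inclusion becomes an isogeny of degree prime to $\ell$, whose kernel and cokernel on $F$-points have order prime to $\ell$. Hence $d(\pi)\doteq d(\widetilde\pi)$ and $\delta(\vp_\pi)\doteq\delta(\vp_{\widetilde\pi})$.
\end{proof}

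\begin{remark}
The results quoted for $\SO_{2n}$ and $\GSp_4$ rest on Arthur's classification, and so on the twisted weighted fundamental lemma assumed there. Theorems~\ref{thmA} and~\ref{thmB} do not use it.
\end{remark}

We call a block of $\Rep_\La(G)$ \emph{generic} if it contains a representation with non-zero $(U,\psi)$-coinvariants.

\begin{corollary}\label{corBlocks}
Suppose that \textup{(H)} holds and that $\FS_G$ is an isomorphism. Then the Fargues--Scholze correspondence induces bijections
\begin{enumerate}[\upshape(i)]
\item from the generic irreducible $k$-representations of $G$ to the conjugacy classes of semisimple parameters over $k$;
\item from the generic blocks of $\Rep_\La(G)$ to the connected components of $X_G$.
\end{enumerate}
\end{corollary}

\begin{proof}
The representation $\cW_c\otimes k$ is finitely generated and projective, with endomorphism ring $\fA_c\otimes k$. So its irreducible quotients are in bijection with the simple modules over this ring, that is, with the $k$-points of $\fA_c$. By (W1) these quotients are the generic irreducible representations lying over $c$. This proves (i). By (W1) again, a block is generic if and only if it contains a non-zero summand of $\cW_G$. The ring $\End_G(\cW_c)=\fA_c$ has no non-trivial idempotent, so $\cW_c$ lies in a single block. This proves (ii).
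\end{proof}

\appendix

\section{Eigenspaces in Weyl groups}\label{appWeyl}

In this appendix we prove Proposition~\ref{propSylow}. Parts (i) and (ii) are integral forms of results of Springer \cite{Spr} and Lehrer--Springer \cite{LS}, and we follow their argument. Put $\gamma=\zeta^{-1}\theta$, so that $Y_{w'}$ is the fixed space of $w'\gamma$. The group $\Delta\subseteq\GL(Y)$ generated by $\Omega_H$, $\theta$ and $\zeta$ has order prime to $\ell$.

\subsection{Proof of (i) and (ii)}
Let $\mathfrak o$ be a finite unramified extension of $\ZZ_\ell$ containing the $|\Delta|$-th roots of unity. The ring $\mathfrak o[Y]^{\Omega_H}$ of invariant polynomial functions on $Y$ is a polynomial ring. We choose homogeneous generators which are eigenvectors for $\gamma$, and let $f_1,\dots,f_j$ be those with eigenvalue $1$. A vector of $Y\otimes K$ lies in some $Y_{w'}\otimes K$ if and only if its orbit is $\gamma$-stable, that is, if and only if the other generators vanish on it. So the finite maps $(f_1,\dots,f_j):Y_{w'}\to\mathbb A^j$ together cover $\mathbb A^j$. It follows that $Y_w$ has rank $j$ and maps onto $\mathbb A^j$.

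Hence every vector of $Y_{w'}\otimes K$ is conjugate into $Y_w\otimes K$. As $\Omega_H$ is finite, one element conjugates all of $Y_{w'}$ into $Y_w$. This proves (i).

An element of $\Omega_H$ which sends a generic vector of $Y_w$ into $Y_w$ lies in $N$. So $\mathfrak o[Y_w]^N$ is finite and birational over the normal ring $\mathfrak o[f_1,\dots,f_j]$, and is equal to it. Thus $\mathfrak o[Y]^{\Omega_H}\to\mathfrak o[Y_w]^N$ is surjective.

The group $\Delta$ acts on the formal torus $Y\otimes\widehat{\mathbb G}_m$, whose tangent space is $Y$. By averaging coordinates, we obtain a $\Delta$-equivariant isomorphism of formal schemes from it to the completion of $Y$ at the origin. This carries $Y_w\otimes\widehat{\mathbb G}_m$, which is the fixed locus of $w\gamma$, to the completion of $Y_w$. So the first of the maps
\[
\cO(Y\otimes\widehat{\mathbb G}_m)^{\Omega_H}\longrightarrow\cO(Y_w\otimes\widehat{\mathbb G}_m)^N\longrightarrow\cO(S_w)^N
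\]
is surjective over $\mathfrak o$. The second is surjective by averaging. The ring $\cO(T)^{\Omega_H}$ is dense in the source, and the target is a finite $\mathfrak o$-module, so $\cO(T)^{\Omega_H}\to\cO(S_w)^N$ is surjective. Finally $\cO(T)^{\Omega_H}$ is spanned by the characters of the Weyl modules of $H$. Extending scalars to $\La$ gives (ii).\qed

\subsection{Proof of (iii)}
The roots which vanish on $Y_w$ form a $w\theta$-stable root system, whose Weyl group fixes $Y_w$ pointwise. By maximality, multiplying $w$ by an element of this group does not change $Y_w$. So we may assume that $w\theta$ preserves a set of positive roots of this system. If the system is not empty, the sum of its positive coroots is a non-central cocharacter fixed by $w\theta$, and $w$ is not elliptic.

Suppose now that no root vanishes on $Y_w$, and put $V=Y_w\otimes k$. Let $\Omega'\subseteq\Omega_H$ be the pointwise stabilizer of $V$. Then $Y^{\Omega'}$ is a $w\gamma$-stable direct summand of $Y$ whose reduction contains $V$, so it contains $Y_w$. Hence $\Omega'$ is trivial, and some $y_0\in V$ has trivial stabilizer in $\Omega_H$. We will find a vector in $Y_w/\ell Y_w$ on which no root vanishes. The corresponding element $s\in S_w(K)$, killed by $\ell$, then has $H_s=T$.

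The $\Omega_H$-equivariant polynomial maps $Y\otimes k\to Y\otimes k$ form a free module over the invariants. It has a homogeneous basis $D_1,\dots,D_r$, where $r=\operatorname{rank}Y$, whose degrees $m_i$ are the exponents of $H$ or zero. Thus $m_i\leqslant h_G-1<\ell$. We choose the $D_i$ to be eigenvectors for $\gamma$, with eigenvalues $\epsilon_i$. Since $y_0$ has a free orbit, the $D_i(y_0)$ form a basis of $Y\otimes k$. They are eigenvectors for $w\gamma$, so exactly $j=\dim V$ of the $\epsilon_i$ equal $1$, say the first $j$.

Let $y^{[\ell]}$ be the coordinatewise $\ell$-th power of $y$ in a basis of $Y/\ell Y$. This map commutes with $\Delta$. So we can write
\begin{equation}\label{eqFrob}
y^{[\ell]}-y=\sum_{i=1}^rg_i(y)D_i(y),
\end{equation}
where $g_i$ is an invariant of degree at most $\ell-m_i$, and an eigenvector for $\gamma$ with eigenvalue $\epsilon_i^{-1}$. In particular $g_i$ vanishes on $V$ for $i>j$. The parts of degree $\ell-m_i$ of the $g_i$ are the coefficients of $y^{[\ell]}$, so they have no common zero on $V\setminus\{0\}$. Homogenizing $g_1,\dots,g_j$ on $V$, we obtain $j$ hypersurfaces in $\mathbb P^j$ with no common point at infinity. They have a common point $y\in V$.

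By \eqref{eqFrob} we have $y^{[\ell]}=y$, so $y\in Y_w/\ell Y_w$. Differentiating \eqref{eqFrob} at $y$ gives $-\mathrm{id}=\sum_idg_i\otimes D_i(y)$, so the $D_i(y)$ span $Y\otimes k$. If a root vanished at $y$, its reflection would fix $y$, hence all the $D_i(y)$, and hence $Y\otimes k$. This is impossible, since $\Omega_H$ has order prime to $\ell$ and so acts faithfully modulo $\ell$.\qed

\section{A Lefschetz formula for Springer fibres}\label{appLef}

We construct the function $a$ of \eqref{eqHL}. Recall that $\lambda$ is dominant and $\theta$-fixed, $L=L_\lambda$, and $f\in\cO(L)^L$.

\subsection{Construction}
Let $P$ be the parabolic subgroup of $H$ with Levi factor $L$ whose unipotent radical has the roots with $(\alpha,\lambda)<0$. Put $\cF=H/P$ and let $\cL=H\times^P\lambda$ be the associated line bundle. Both carry actions of $H\rtimes\theta^{\ZZ}$, with $\theta$ acting trivially on the fibre at the base point. Let
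\[
\widetilde H=\{(y,gP)\in H\times\cF:\ g^{-1}yg\in P\},
\]
with projection $\mathrm{pr}:\widetilde H\to H$. Let $\widetilde f$ be the function on $\widetilde H$ given by evaluating $f$ at the image of $g^{-1}yg$ in $L$.

The scheme $\widetilde H$ is the inverse image of the diagonal under the smooth map $H\times\cF\to\cF\times\cF$, $(y,z)\mapsto(yz,z)$. So it is regularly embedded in $H\times\cF$, and $\cK=R\,\mathrm{pr}_*\cL$ is an equivariant perfect complex on $H$. The map $[q]:y\mapsto y^q$ lifts to $\widetilde H$, acting trivially on $\cF$. This gives a base change morphism $[q]^*\cK\to\cK$. On $X_H$ we thus have an endomorphism of perfect complexes
\[
\sigma^*\cK\xrightarrow{\ \Phi\ }(\Phi\sigma\Phi^{-1})^*\cK=(\sigma^q)^*\cK\longrightarrow\sigma^*\cK\xrightarrow{\ \widetilde f\ }\sigma^*\cK,
\]
where all pullbacks are derived. Let $a\in\cO(X_H)$ be its trace. The construction is $H$-equivariant, so $a\in\fA_H$.

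\subsection{The value at a standard point}
Let $(\Phi,\sigma)$ be standard. Traces commute with base change. The fibre of $\cK$ at $\sigma$ is $R\Gamma(\cF,\mathscr C_\sigma\otimes\cL)$, where $\mathscr C_\sigma$ is the derived restriction of $\cO_{\widetilde H}$ to $\{\sigma\}\times\cF$. Locally, $\mathscr C_\sigma$ is the Koszul complex of the equations $\sigma z-z=0$. Since $\sigma$ has finite order, it is linear in suitable formal coordinates at a fixed point. So the fixed locus $\cF^\sigma$ is smooth, and the $i$-th homology sheaf of $\mathscr C_\sigma$ is the sheaf $\Omega^i_{\cF^\sigma}$ of differential $i$-forms. As $q$ is prime to the order of $\sigma$, we have $\cF^{\sigma^q}=\cF^\sigma$.

In these coordinates, the morphism $\mathscr C_{\sigma^q}\to\mathscr C_\sigma$ is the map of Koszul complexes given by
\[
\sigma^qz-z=(1+\sigma+\dots+\sigma^{q-1})(\sigma z-z).
\]
It therefore acts on $\Omega^i_{\cF^\sigma}$ by $q^i$. Hence, for $t\in T(K)$,
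\begin{equation}\label{eqTrace}
a(t\Phi,\sigma)=\sum_i(-q)^i\operatorname{tr}\bigl(\widetilde f\circ t\Phi\mid R\Gamma(\cF^\sigma,\Omega^i_{\cF^\sigma}\otimes\cL)\bigr),
\end{equation}
where the traces are alternating sums, and $\widetilde f$ is locally constant on $\cF^\sigma$.

Take $t$ outside a suitable countable union of proper subvarieties of $T$; such $t$ are Zariski dense. Then the Zariski closure of the group generated by $t\Phi$ contains $(T^\Phi)^\circ$. Since $\Phi$ preserves a Borel subgroup of $H_\sigma$, the centralizer of this torus in $H_\sigma$ is $T$. The connected components of $\cF^\sigma$ are flag varieties of $H_\sigma$, so the fixed points of $(T^\Phi)^\circ$ on $\cF^\sigma$ are those of $T$. These correspond to the elements $\mu\in\Omega_H\lambda$, and the fixed points of $t\Phi$ correspond to those with $\Phi\mu=\mu$.

At the point $\mu$, the cotangent space of $\cF^\sigma$ is $\fn_\mu^\sigma$, and $\det(1-t\Phi\mid\fn_\mu^\sigma)\neq0$ for general $t$. The operator $\widetilde f\circ t\Phi$ acts on the fibre of $\cL$ by $b_\mu\mu(t)$, for a constant $b_\mu$. At the base point, $b_\lambda=\lambda(\Phi)f(\sigma)$. We apply the Woods Hole fixed point formula \cite[III, 6.12]{SGA5} to each term of \eqref{eqTrace}. The identity
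\[
\sum_i(-q)^i\operatorname{tr}\Bigl(t\Phi\,\Big|\,\bigwedge\nolimits^i\fn_\mu^\sigma\Bigr)=\det(1-q\,t\Phi\mid\fn_\mu^\sigma)
\]
then gives \eqref{eqHL} on a dense set of $t$, and so as an identity of rational functions.\qed

\end{document}
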